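\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}

\title{A note on entropies of automorphisms of full shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the topological entropies of automorphisms of a full shift, that is, of reversible one-dimensional cellular automata. They are exactly the non-negative $\Sigma_2$ numbers. The answer is the same on every uncountable sofic shift, and it does not change if reversibility is dropped. In particular, the entropy of an automorphism need not be upper semicomputable.
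\end{abstract}

\section{Outline}

Which numbers are topological entropies of automorphisms of a full shift? The question goes back to Lind \cite{Li87}, who showed that these numbers are dense in $[0,\infty)$ and include the logarithms of all weak Perron numbers. More is known about cellular automata that need not be reversible. Their entropy cannot be computed from the local rule \cite{HuKaCu92}, and its possible values were described in recursion-theoretic terms in \cite{Ho09} for dimensions at least three and in \cite{GuZi12} for dimension two. Guillon and Zinoviadis \cite{GuZi12} also realized every non-negative upper semicomputable number in dimension one. Their construction erases incorrect configurations, which an automorphism cannot do. For reversible rules there are undecidability results \cite{Hot24}, while for group cellular automata the entropy is computable \cite{CaDeKaMa26}. To our knowledge, the set of values in the reversible case has remained unknown. We determine it.

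\begin{theorem}
\label{thm:Main}
Let $X$ be an uncountable sofic shift, for example a full shift on at least two letters. For a real number $\alpha \geq 0$, the following are equivalent:
\begin{itemize}
\item $\alpha$ is the entropy of an automorphism of $X$,
\item $\alpha$ is the entropy of a cellular automaton on $X$,
\item $\alpha$ is a $\Sigma_2$ number.
\end{itemize}
\end{theorem}

The result of \cite{GuZi12} is usually quoted as a characterization in dimension one, so we stress that $\Sigma_2$ is strictly larger than the class of upper semicomputable numbers. The entropy is upper semicomputable whenever a column of some fixed width carries all of it, as happens for one-sided neighborhoods. Theorem~\ref{thm:Main} shows that this fails for two-sided neighborhoods. Example~\ref{ex:Wide} illustrates the reason.

Our last step uses the conveyor belt method of Salo \cite{Sa18}, which has its roots in \cite{KiRo90}. One automorphism simulates another on whatever well-formed segments a configuration happens to contain. The ends of the segments never move, and anything that reaches an end is turned back, so no error state is needed. Our main construction stacks infinitely many simulations that likewise need no error state. The entropy is produced by a one-way additive coupling, like the one that sends information along a chain of belts in the free product theorem of \cite{Sa18}, and the simulated levels decide how often the coupling is switched on. The belts themselves then move the result to an arbitrary uncountable sofic shift.

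Self-simulation comes from \cite{Ga01,DuRoSh12}, and a reversible version with partially defined rules appears in \cite{Zi16}. Lowering a frequency level by level is an idea of \cite{HoMe10}. What we add is a simulation that is a bijection on all configurations, in which a damaged part does nothing, and in which every level notices the end of a half-line.

\section{Definitions}

We write $\N = \{0,1,2,\ldots\}$. For a subshift $X \subset A^\Z$, the cellular automata on $X$ form the monoid $\End(X)$, and the bijective ones form the group $\Aut(X)$.

Let $f \in \End(X)$ and let $W \subset \Z$ be a finite interval. The \emph{$W$-itinerary} of $z \in X$ is the sequence $(f^t(z)|_W)_t$. If $N(W,t)$ is the number of words of length $t$ that occur in $W$-itineraries, then
\[ h_W(f) = \lim_t \tfrac1t \log N(W,t) = \inf_t \tfrac1t \log N(W,t), \]
and the \emph{entropy} of $f$ is $h(f) = \sup_W h_W(f)$.

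A real number is \emph{upper semicomputable} if it is the infimum of a computable sequence of rationals. It is $\Sigma_2$ if it equals $\sup_k \inf_m q_{k,m}$ for a computable double sequence of rationals \cite{ZhWe01}. The $\Sigma_2$ numbers are preserved by increasing affine maps with computable coefficients.

A \emph{wire} holds one bit, and a \emph{circuit} is a sequence of NOT, controlled NOT and Toffoli gates on wires. Each gate is an involution involving at most three wires. Fix a universal one-tape Turing machine $\mathcal U$ with polynomial overhead. We need two standard circuits.
\begin{itemize}
\item[(C1)] There is a circuit of $O(m)$ gates that flips one wire if and only if $m$ given wires are all $0$. It borrows $m-2$ further wires, whose contents are arbitrary and are restored \cite[Lemma~7.2]{Ba95}.
\item[(C2)] Given a word $v$ and numbers $m,t$ with $|v|+m \leq t$, there is a circuit of $O(t^2)$ gates on wires $\xi,\eta \in \{0,1\}^m$ and $O(t^2)$ \emph{tableau} wires with the following properties. It fixes $\xi$ and the tableau wires, and adds to $\eta$ (modulo $2$) a function of them. If the tableau wires are $0$, and $\mathcal U$ halts on $v\xi$ within $t$ steps with an output of $m$ bits, then this output is what is added.
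\end{itemize}
The circuit (C2) writes the space-time diagram of $\mathcal U$ on the tableau wires row by row, adds the output to $\eta$, and undoes the writing, as in \cite{Be73}. The $i$th gate can be computed in time polynomial in $\log m$ for (C1), and in $|v| + \log t$ for (C2).

\section{Lemmas about entropy}

\begin{lemma}
\label{lem:Necessary}
If $X$ is sofic and $f \in \End(X)$, then $h(f)$ is $\Sigma_2$.
\end{lemma}

\begin{proof}
The language of $X$ is decidable, so $N(W,t)$ is computable. Now use $h(f) = \sup_W \inf_t \frac1t \log N(W,t)$.
\end{proof}

The next lemma lets us prove upper bounds one orbit at a time, with constants that depend on the orbit.

\begin{lemma}
\label{lem:Orbits}
The entropy of $f \in \Aut(X)$ is the supremum of the entropies of its restrictions to closures of $f$-orbits.
\end{lemma}

\begin{proof}
The support of an ergodic $f$-invariant measure is an orbit closure. Apply the variational principle.
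\end{proof}

\begin{example}
\label{ex:Wide}
Take cells of types $L$ and $R$, each carrying a bit, together with symbols $1,\ldots,m$ and $\bot$. The legal pairs of neighbors are $(L,L)$, $(L,1)$, $(j,j+1)$, $(m,R)$ and $(R,R)$. A cell in an illegal pair becomes $\bot$. Otherwise an $L$-cell copies the bit on its left, an $R$-cell copies the bit on its right, and a numbered cell stays as it is. This rule has radius $1$ and entropy $2\log 2$, but $h_W = \log 2$ for $1 \leq |W| \leq m+1$.
\end{example}

Information arrives here from both ends of the line, and only a wide window sees both streams. In our automorphisms, one rule will allow junctions of unboundedly many widths, with wider junctions admitting more information.

\section{Conveyor belts}

We recall the embedding of \cite[Lemma~7]{Sa18}. Let $X$ be an uncountable sofic shift and $A$ an alphabet. There are a word $w$, a set $U$ of $|A|^2$ words of equal length with $(wU)^*w$ contained in the language of $X$, and a monoid embedding $f \mapsto \hat f$ of $\End(A^\Z)$ into $\End(X)$, which works as follows. The map $\hat f$ keeps every maximal run $\cdots w u_1 w u_2 w \cdots$ in place and rewrites only the words $u_i \in U$. Identifying $U$ with $A^2$, a run consists of two tracks. These are read in opposite directions and glued together at each end of the run, and $f$ is applied along the resulting belt.

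\begin{lemma}
\label{lem:Belts}
If $f \in \Aut(A^\Z)$, then $\hat f \in \Aut(X)$ and $h(\hat f) = 2h(f)$.
\end{lemma}

\begin{proof}
A monoid embedding preserves invertibility. On a finite run, $\hat f$ permutes a finite set. A one-sided infinite run unfolds into one copy of $(A^\Z,f)$, and a two-sided infinite run consists of two copies. Thus every orbit closure embeds in a product of finite systems and at most two copies of $f$, and Lemma~\ref{lem:Orbits} gives $h(\hat f) \leq 2h(f)$. A two-sided infinite run can have arbitrary contents, so equality holds.
\end{proof}

It therefore remains to realize each positive $\Sigma_2$ number on some full shift.

\section{Machines}
\label{sec:Machines}

In this section and the next, $\gamma \in (3/4,1)$ is a fixed $\Sigma_2$ number.

\begin{lemma}
\label{lem:Fractions}
There are a nondecreasing sequence $\gamma_k \to \gamma$ and integers $1 \leq a_{k,n} \leq 2^n$, for $n \geq k \geq 1$, such that $\prod_{n \geq k} a_{k,n}2^{-n} = \gamma_k$ and $a_{k,n}$ is computable in time polynomial in $n$.
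\end{lemma}

\begin{proof}
Taking finite maxima and minima, we can write $\gamma = \sup_k \gamma_k$ and $\gamma_k = \inf_n q_{k,n}$, where $\gamma_k$ is nondecreasing and the computable rationals $q_{k,n} \in [1/2,1]$ are nonincreasing in $n$. Replace $q_{k,n}$ by the best approximation found in $n$ steps of computation, or by $1$ if there is none. It is then computable in time polynomial in $n \geq k$.

Put $P_{k-1} = 1$, and let $a_{k,n}$ be the least integer for which $P_n = P_{n-1}a_{k,n}2^{-n}$ is at least $q_{k,n}$. Then $1 \leq a_{k,n} \leq 2^n$ and $q_{k,n} \leq P_n < q_{k,n} + 2^{-n}$, so $P_n \to \gamma_k$. The numbers $P_n$ have $O(n^2)$ bits.
\end{proof}

Define $o_n(p) = (1-2^{-n})a_{p,n}2^{-n}$ if $1 \leq p \leq n$, and $o_n(p) = 1-2^{-n}$ otherwise. Put $B_n = 2^{3n}$ and $T_n = 2^{8n}$.

A \emph{cell of level $n$} holds an \emph{address} $a \in \Z/2B_n\Z$, a \emph{clock} $c \in \Z/T_n\Z$, a \emph{parameter} $0 \leq p < 2^n$, and two wires. Its states are all the words of $\lambda_n = 12n+3$ bits. The \emph{machine of level $n$} acts on cells indexed by $\N$. Edge $x$ joins the cells $x$ and $x+1$. It is \emph{matched} if these cells have the same clock and parameter, and addresses of the form $a$ and $a+1$.

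The machine is specified by a \emph{program}, which assigns to each pair $(c,p)$ an address and an involution of $\{0,1\}^4$. A matched edge is \emph{active} if its left cell has the address assigned to its clock and parameter. In one step, every active edge applies the assigned involution to the four wires of its cells, and then all clocks increase by $1$. Two active edges never share a cell, so this is a bijection. Whether an edge is matched does not depend on time. A \emph{diagram} is an orbit $s(x,\tau)$, where $x \in \N$ and $\tau \in \Z$, and we call $\tau$ a \emph{row}.

A \emph{block} is a run of cells, joined by matched edges, with the addresses $0,\ldots,B_n-1$ (an \emph{even} block) or $B_n,\ldots,2B_n-1$ (an \emph{odd} block). The first $\lambda_{n+1}$ wires of a block form its \emph{register}, which we read as a state of level $n+1$. The last three wires are \emph{flags} $b_1,b_2,b_3$, with $b_1$ and $b_2$ in the last cell. The remaining wires are \emph{scratch}, and the block is \emph{clean} if they are all $0$. The role of a wire depends only on the address of its cell, so we can use these terms outside blocks too.

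An edge is \emph{open} in a given row if
\begin{itemize}
\item it is matched,
\item its clock, as an integer in $[0,T_n)$, is less than $o_n(p)T_n$, and
\item all the wires of its left cell that are not register wires are $0$.
\end{itemize}
An edge is \emph{sparse} if it is open in at most $t/2+O(1)$ of any $t$ consecutive rows. The constant may depend on the edge.

The parameter $0$ means that no $\gamma_k$ has been chosen yet. A parameter $p^+$ of level $n+1$ is \emph{compatible} with a parameter $p$ of level $n$ if $p^+ = p$, or if $p = 0$ and $p^+ = n+1$.

Consider a block with parameter $p$ and register $r$, followed by a block with register $r'$ and third flag $b_3'$. Put $\varphi = 0$ if the edge between the states $r,r'$ is open at level $n+1$ and the parameter of $r$ is compatible with $p$. Otherwise put $\varphi = 1$. The block has six \emph{jobs}.
\begin{enumerate}
\item Add $\varphi$ to $b_1$.
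\item Add $b_1$ to $b_2$. If $p = 0$, also flip $b_3$ and $b_3'$.
\item If the edge between $r$ and $r'$ is active at level $n+1$, apply its involution.
\item Replace the clock $c$ of $r$ by $-c$.
\item Replace the clock $c$ of $r$ by $1-c$.
\item Add $\varphi$, computed from the new registers, to $b_1$.
\end{enumerate}
Each job is an involution of $O(n)$ wires. Note that the jobs of level $n$ refer to the program of level $n+1$.

\begin{lemma}
\label{lem:Programs}
There are $n_0 \geq 3$ and programs for all levels $n \geq n_0$ with the following property. In a diagram whose edges are all matched, no wire changes in rows with clock less than $(1-2^{-n})T_n$. The net effect of the remaining rows of a clock period is that the six jobs are performed in order, each first by the clean even blocks and then by the clean odd blocks.
\end{lemma}

\begin{proof}
The \emph{zone} of a block consists of that block and the next one. Zones of blocks of the same parity are disjoint, and a program can run the same circuit in all of them at once, as follows. For each gate, move its wires to the beginning of the zone by transpositions of adjacent wires, apply the gate at the first edge of the zone, and repeat the transpositions in reverse order. Each of these operations takes place at an edge inside the zone and gets a row of its own, so a gate takes $O(B_n)$ rows.

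At the left end of the diagram, a zone may be incomplete. It then lacks its first edge. The gate is skipped, and those transpositions that do take place are undone, so all wires come back unchanged.

Next we give a circuit that performs a job $J$ if the block is clean, and does nothing otherwise. Let $\xi$ be the wires on which $J$ acts. Let $E$ be a circuit of type (C2) computing $J$, with $\eta$ and the tableau among the scratch wires of the block. Borrow a scratch wire $\delta$ of the next block, let $\Sigma$ exchange $\xi$ and $\eta$ if $\delta = 1$, and put $D = E\Sigma E$.

Whatever the wires contain, $E$ and $\Sigma$ are involutions, and hence so is $D$. If $\delta = 0$, then $D$ does nothing. If $\delta = 1$ and the block is clean, then $D$ acts on $(\xi,\eta)$ by
\[ (\xi,0) \mapsto (\xi,J\xi) \mapsto (J\xi,\xi) \mapsto (J\xi,0), \]
because $J$ is an involution. So the bijection $D$ preserves the set of clean states, and therefore also its complement.

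Let $V$ flip $\delta$ if the block is clean. For this we use (C1), borrowing further scratch wires of the next block. The required circuit is $VDVD$. On a clean block, exactly one of the two copies of $D$ sees $\delta = 1$, and $J$ is performed. On any other block, $V$ does nothing and $D^2$ is the identity. In both cases the borrowed wires are restored.

It remains to supply the circuits $E$. For a word $\omega$, let $M_n(\omega)$ be the machine obtained by taking, for job $j$, the circuit (C2) in which $\mathcal U$ spends $2^n$ steps running the algorithm with text $\omega$ on the input $(\omega,n,j,p,\xi)$. This uses $O(4^n)$ scratch wires. Each job has $O(B_n)$ gates, so all the work takes $O(2^{6n})$ rows. We place these among the last $2^{7n}$ rows of the period, and use the identity in all other rows. If something does not fit, we use the trivial program.

The program of $M_n(\omega)$ can be evaluated at $(c,p)$ in time polynomial in $|\omega|+n$, since this requires only locating one gate, and not running $\omega$. The number $o_n(p)$ is computable in polynomial time by Lemma~\ref{lem:Fractions}. Hence there is a polynomial-time algorithm that, given $(\omega,n,j,p,\xi)$, returns the result of job $j$ of level $n$ as defined from $M_{n+1}(\omega)$. Let $\omega$ be the text of this algorithm. For all sufficiently large $n$, everything fits and $\mathcal U$ finishes within $2^n$ steps. The machines $M_n(\omega)$ are as required.
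\end{proof}

Fix these programs and this $n_0$, and put
\[ \kappa_0 = \prod_{n \geq n_0}(1-2^{-n}), \qquad \beta = \kappa_0\gamma, \qquad Q_n = \prod_{m=n_0}^{n-1}B_m, \qquad U_n = \prod_{m=n_0}^{n-1}T_m. \]
Since $\kappa_0 \geq 3/4$, we have $\beta > 1/2$. A \emph{base diagram} is a diagram of level $n_0$ in which all parameters are $0$.

\section{Simulation}

We call the edge leaving a block to the right its \emph{exit}. We say that a clean block is \emph{perfect} if the parameter in its register is compatible with its own, and if $b_1 = \varphi$ and $b_2 = b_3 = 0$ in every row with clock $0$.

\begin{lemma}
\label{lem:Simulation}
Let $s$ be a diagram of level $n \geq n_0$ with finitely many sparse edges. Then all but finitely many cells have the same parameter $p$ and are tiled by consecutive clean blocks, numbered $0,1,2,\ldots$, so that the following hold.
\begin{enumerate}
\item The registers of these blocks in the rows with clock $0$ form a diagram $s^+$ of level $n+1$.
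\item If edge $i$ of $s^+$ is sparse, then so is the exit of block $i$.
\item If $p = 0$, then $s$ has a sparse edge.
\item All but finitely many of the blocks are perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
Unmatched edges are sparse, so there are finitely many. They are never active, so the part of $s$ beyond them is a diagram in its own right, and Lemma~\ref{lem:Programs} applies to it. In particular, the scratch wires have the same contents in all rows in which an edge can be open. A block that is not clean thus has an edge that is never open, so there are finitely many such blocks. We number the blocks that come after them.

Nothing to the left of block $0$ has any net effect on the numbered blocks. Active edges of level $n+1$ are disjoint, and job~3 does not change which edges are active. Jobs~4 and~5 together add $1$ to each simulated clock. Hence one period performs one step of the machine of level $n+1$, which proves the first claim.

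Fix a numbered block $i$, and let $\theta = b_1+\varphi$ at the start of a period. After job~1 we have $b_1 = \theta$, and after job~6 we have $b_1 = \theta+\varphi$ for the new value of $\varphi$. So $\theta$ is the same in all periods, and job~2 adds it to $b_2$. If $\theta = 1$, then $b_2 = 1$ at the start of every other period, and the exit is sparse. If $\theta = 0$ and $b_2 = 1$, the exit is never open. If $\theta = b_2 = 0$, then the exit is open only during periods with $\varphi = 0$, and in these edge $i$ of $s^+$ is open. This proves the second claim. It also shows that the exit is sparse if the parameter in the register is not compatible with $p$.

If $p = 0$, then the flag $b_3$ of block $0$ is flipped exactly once per period, so the edge to the right of its cell is sparse. This is the third claim. In every later block, $b_3$ is flipped twice per period or not at all, and if its value is $1$, the corresponding edge is never open. So every block $i \geq 1$ without a sparse edge inside it or at its exit is perfect.
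\end{proof}

\begin{proposition}
\label{prop:Upper}
Let $s$ be a base diagram with finitely many sparse edges, and let $\epsilon > 0$. Then there are arbitrarily large $x$ such that
\begin{itemize}
\item edge $x$ is open in at most $(\beta+\epsilon)t+O(1)$ of any $t$ consecutive rows, and
\item the sequence $(s(x+1,\tau),s(x+2,\tau))_\tau$ contains at most $2^{\epsilon t+O(1)}$ words of length $t$.
\end{itemize}
\end{proposition}

\begin{proof}
By the second claim of Lemma~\ref{lem:Simulation}, $s^+$ also has finitely many sparse edges. Iterating, we obtain a diagram $s_n$ for every level $n \geq n_0$, with an eventual parameter $p_n$. By the fourth claim, $p_{n+1}$ is compatible with $p_n$. A cell of $s_n$ corresponds to $Q_n$ consecutive cells of $s$, and a row of $s_n$ to $U_n$ consecutive rows. Passing repeatedly to exits, each edge of $s_n$ corresponds to an edge $x \geq Q_n-1$ of $s$, which is sparse if the former is.

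If all $p_n$ were $0$, every $s_n$ would have a sparse edge, and $s$ would have infinitely many. So there is $k > n_0$ with $p_n = 0$ for $n < k$ and $p_n = k$ for $n \geq k$. Then
\[ \prod_{m \geq n_0} o_m(p_m) = \kappa_0\gamma_k \leq \beta. \]
Choose $n$ so that $\prod_{m=n_0}^{n-1}o_m(p_m) \leq \beta+\epsilon$ and $10\lambda_n/Q_n \leq \epsilon$. Let $x$ correspond to an edge of $s_n$ so far to the right that all blocks of levels below $n$ considered in what follows are perfect.

The exit of a perfect block is open only when the edge it simulates is open. So edge $x$ can be open only when, for every $n_0 \leq m < n$, the clock of level $m$ is less than $o_m(p_m)T_m$. These clocks run through all combinations of values during one row of $s_n$, which gives the first claim.

At the start of a period, a perfect block is determined by its register and the next register. Hence a fixed interval of $L$ cells of level $m$ is then determined by at most $L/B_m+3$ consecutive cells of level $m+1$. By induction, at the start of a row of $s_n$, a fixed interval of $L$ cells of $s$ is determined by at most $L/Q_n+6$ cells of $s_n$. The behavior of the cells $x+1$ and $x+2$ during the next $U_n$ rows is determined by an interval of $2U_n+2$ cells. Since $U_n \geq Q_n$, it is determined by at most $10U_n/Q_n$ cells of $s_n$, and thus by at most $\epsilon U_n$ bits. The second claim follows.
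\end{proof}

\begin{proposition}
\label{prop:Lower}
Let $n > k > n_0$. There is a base diagram in which, for at least $\kappa_0\gamma_kU_n$ rows $\tau \in [0,U_n)$, all the edges $x \geq Q_k$ are open.
\end{proposition}

\begin{proof}
Put $p_m = 0$ for $m < k$ and $p_m = k$ for $m \geq k$. We define row $0$ at each level from $n$ down to $n_0$. At level $m$, cell $x$ has address $x$, clock $0$ and parameter $p_m$. At level $n$ all wires are $0$, so all edges are open in row $0$. At a level $m < n$, the blocks are clean, their registers hold the cells of level $m+1$, and $b_1 = \varphi$ and $b_2 = b_3 = 0$.

By the proof of Lemma~\ref{lem:Simulation}, each of these diagrams simulates the next, and $b_1 = \varphi$ and $b_2 = 0$ at the start of every period. The flag $b_3$ is $0$ at the start of every period, except in block $0$ at the levels $m < k$. These exceptional blocks correspond to cells $x < Q_k$ of the base diagram.

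Take $\tau \in [0,U_n)$ such that the clock of each level $m < n$ is less than $o_m(p_m)T_m$. By downward induction on the level, every edge that corresponds to a base edge $x \geq Q_k$ is open. The number of such $\tau$ is $U_n\prod_{m=n_0}^{n-1}o_m(p_m) \geq \kappa_0\gamma_kU_n$.
\end{proof}

\section{Entropies of automorphisms}

We now let information flow leftward through the open edges of a base diagram. If the diagram extends over the whole line, it has no left end to force a choice of $\gamma_k$, and it may let more information through than we want. We therefore add a second, faster stream. It comes from the left and lives on cells of another type, so it is present only when the diagram ends somewhere. The entropy will be the sum of the rates of the two streams.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
By Lemmas~\ref{lem:Necessary} and~\ref{lem:Belts}, it suffices to realize a given $\Sigma_2$ number $\alpha > 0$ by an automorphism of some full shift. Let $\kappa = \prod_{n \geq 1}(1-2^{-n})$, which is computable and positive. Choose a rational $q > 0$ so that the number $\gamma$ defined by
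\[ \alpha = q(2+\kappa\gamma)\log 2 \]
lies in $(3/4,1)$. Then $\gamma$ is $\Sigma_2$, and we apply the previous two sections to it.

Let $S$ be the set of states of level $n_0$ with parameter $0$, and put $\sigma = \log_2|S|$. The number $\kappa/\kappa_0 \leq 1$ is rational. Choose an integer $m$ such that $d = m\kappa/\kappa_0$ and $K = m/q$ are integers, and put $d' = 2m$. Since $\beta > 1/2$, we can take $m$ so large that
\[ K \geq 3, \qquad 2\sigma+d \leq d', \qquad \sigma+d/2 \leq \beta d. \]
We have $\alpha = \frac1K(d'+\beta d)\log 2$.

\medskip\noindent\emph{The automorphism.}
Every cell has a \emph{phase} in $\Z/K\Z$ and a type, $L$ or $R$. An $L$-cell carries a symbol $u \in \Z/2^{d'}\Z$. An $R$-cell carries a \emph{control state} in $S$ and a symbol $v \in \Z/2^d\Z$. An edge is \emph{$R$-linked} if it joins two $R$-cells with phases of the form $(j,j+1)$, and \emph{$L$-linked} if it joins two $L$-cells with phases of the form $(j+1,j)$. The map $F$ performs the following operations, and then adds $1$ to all phases.
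\begin{itemize}
\item At an $R$-linked edge $x$ with phases $(0,1)$, add $v_{x+1}$ to $v_x$ if the control states make the edge open. Then, if they make it active, apply its involution.
\item At an $R$-cell with phase $2$, add $1$ to the clock.
\item At an $L$-linked edge $x$ with phases $(1,0)$, add $u_x$ to $u_{x+1}$.
\end{itemize}
These are bijections on disjoint sets of cells, and the sets are determined by the types and phases. So $F$ is an automorphism of a full shift. It does not change which edges are linked, and each linked edge operates once in every \emph{round} of $K$ steps.

Consider a maximal $R$-linked half-line extending to the right. Choose coordinates so that it is $\N$ and cell $x$ has phase $t+x$ at time $t$. Let $s(x,\tau)$ be the control state of cell $x$ at time $K\tau-x$. From this time on, the cell takes part in the operation of its right edge, then in that of its left edge, and then advances its clock. Since active edges are disjoint, these are exactly the operations of row $\tau$ of the machine. Thus $s$ is a base diagram, and every base diagram arises in this way.

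Openness of an edge does not depend on the wires of its right cell. So $v_{x+1}$ is added to $v_x$ at time $K\tau-x$ exactly when edge $x$ is open in row $\tau$ of $s$. In other words, each row sweeps leftward at unit speed.

\medskip\noindent\emph{The upper bound.}
Fix a point $z$, an interval $W$ and $\epsilon > 0$. We will choose an edge on each side of $W$. The evolution of the cells between these edges is determined by their initial contents and by the inputs received through the two edges. Say that an edge \emph{costs} $\rho$ if, along the orbit of $z$, it delivers at most $2^{\rho t+O(1)}$ different sequences of inputs in $t$ consecutive rounds.

An unlinked edge costs $0$. An $L$-linked edge costs $d'$ on the left of $W$, and $0$ on the right. An $R$-linked edge costs $\sigma$ on the left, where only the control state of the outer cell matters. On the right it costs $\sigma+d$, and the symbol $v$ of the outer cell is needed only when the edge is open.

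If all edges of $z$ are $R$-linked, the total cost is $2\sigma+d \leq d'$. Suppose they are not. On the left, any edge costs at most $d'$. On the right, we can find an edge of cost $0$, unless $z$ has a maximal $R$-linked half-line extending to the right. In that case, let $s$ be its base diagram.

If $s$ has infinitely many sparse edges, take one beyond $W$. It costs $\sigma+d/2 \leq \beta d$. Otherwise, take an edge $x$ beyond $W$ as in Proposition~\ref{prop:Upper}. When it operates in row $\tau$, the control state of its outer cell is determined by $s(x+1,\tau)$ and $s(x+2,\tau)$. So it costs $\epsilon+(\beta+\epsilon)d$.

As $W$ and $\epsilon$ are arbitrary, the orbit closure of $z$ has entropy at most $\frac1K(d'+\beta d)\log 2$. By Lemma~\ref{lem:Orbits}, $h(F) \leq \alpha$.

\medskip\noindent\emph{The lower bound.}
Fix $k > n_0$ and let $W = [-1,Q_k]$. For $n > k$, put an $R$-linked half-line on $\N$, with the base diagram of Proposition~\ref{prop:Lower}. Put an $L$-linked half-line on the negative integers. With these choices fixed, the symbols $u$ and $v$ evolve linearly and independently of each other, and no influence travels faster than one cell per step.

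Let $\tau$ be one of the rows given by the proposition, with $K\tau \geq Q_k$. The edges $K\tau,K\tau-1,\ldots,Q_k$ operate at the times $0,1,2,\ldots$, and all of them are open. Hence the initial symbol $v_{K\tau+1}$ first influences cell $Q_k$ after $K\tau+1-Q_k$ steps, and it does so with coefficient $1$. If we vary the initial symbols at these cells only, then different choices give different itineraries of cell $Q_k$, as one sees by looking at the nearest cell where the choices differ. The same argument applies to cell $-1$ and the initial symbols $u$ of the $L$-cells with phase $1$. Therefore
\[ \log_2 N(W,KU_n+1) \geq (d'+\kappa_0\gamma_k d)U_n - O(1), \]
where the constant does not depend on $n$. Letting $n \to \infty$ gives $h_W(F) \geq \frac1K(d'+\kappa_0\gamma_k d)\log 2$. Letting $k \to \infty$ gives $h(F) \geq \alpha$.
\end{proof}

On a countable subshift every cellular automaton has zero entropy, so Theorem~\ref{thm:Main} determines the possible entropies on all sofic shifts.

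\section{Computability}

Every non-negative computable number is covered by the theorem. For example, the binary full shift has an automorphism of entropy $1$, which is not the logarithm of an algebraic number. Lower semicomputable numbers are also $\Sigma_2$. Taking one that is not computable, and recalling that each $h_W(f)$ is upper semicomputable, we obtain the following.

\begin{corollary}
There is $f \in \Aut(\{0,1\}^\Z)$ whose entropy is not upper semicomputable. In particular, $h_W(f) < h(f)$ for every finite interval $W$.
\end{corollary}

This cannot happen on a one-sided full shift, where a column as wide as the neighborhood carries all the entropy. Our machines move wires in both directions, so they do not apply there.

\begin{question}
Is every non-negative upper semicomputable number the entropy of an automorphism of some one-sided full shift?
\end{question}

\end{document}
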